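\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arccot}{arccot}

\begin{document}
\title[The kernel of TQFT for a one-holed torus]{The kernel of the TQFT representation for a one-holed torus with a fixed color}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a nonzero color $2c$ on the boundary of a one-holed torus. We prove that, for all large primes $p$, the kernel of the projective $SO(3)$-TQFT representation of the mapping class group is generated by the center and the $p$-th powers of Dehn twists. The image is therefore the $(2,3,p)$ triangle group. It is thin, and at the root of unity $e^{2\pi i/p}$ it is discrete and Anosov. At this root, the spectral radius of a pseudo-Anosov class with stretch factor $\lambda$ tends to $\lambda^{c-1/2}$. The proofs use a limit of the representations on an infinite-dimensional Pontryagin space, and a non-vanishing theorem for iterated integrals of a theta function.
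\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p\geq5$ be a prime, put $d=(p-1)/2$, and let $\mathcal T_c$ be a torus with one banded point colored $2c$, where $0\le c\le d-1$. The Integral TQFT of Gilmer and Masbaum \cite{GM1} assigns to $\mathcal T_c$ a lattice of rank $d-c$ over $\BZ[\zeta_p]$. On this lattice there is a representation $\rho_p$ of a central extension of $\Gamma_{1,1}$, the mapping class group of the one-holed torus. The quotient of $\Gamma_{1,1}$ by its center is $PSL(2,\BZ)$, with generators $S:\tau\mapsto-1/\tau$ and $T:\tau\mapsto\tau+1$. The center and the $p$-th powers of Dehn twists act by scalars. So $\rho_p$ induces a projective representation $\bar\rho_p$ of the triangle group
$$\Delta_p=\la S,T\mid S^2,\ (ST)^3,\ T^p\ra .$$

In \cite{GM2}, Gilmer and Masbaum computed matrices for $\rho_p$ in order to study its reductions $\rho_{p,N}$ modulo $h^{N+1}$, where $h=1-\zeta_p$. For $c=0$ the image of $\rho_p$ is finite. They conjectured that it is infinite for $c>0$, and they expected this difference to reflect the hyperbolic geometry of a torus with boundary. Behind their conjecture lie two basic problems about TQFT representations. Is the kernel generated by the obvious elements? Is the image an arithmetic group?

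Korinman \cite{Ko} gave a criterion for the image to be infinite and verified it in many cases. The kernel is understood when the rank $d-c$ is two, through the work of Funar and Kohno on the Burau representation \cite{FK}. For fixed rank, Santharoubane \cite{Sa} showed that $\rho_p$ converges as $p\to\infty$ to a symmetric power of the standard representation of $SL(2,\BZ)$. He deduced that each pseudo-Anosov class eventually has infinite order, as conjectured in \cite{AMU}. For a few small surfaces at $p=5$, Deroin and Eynard \cite{DE} identified the image with a complex hyperbolic lattice. Density and reductions at unramified primes are treated in \cite{DGS}.

Here we fix the color, so that the rank grows with $p$, and we solve both problems for large $p$. We embed $\BZ[\zeta_p]$ in $\BC$ by $\zeta_p\mapsto e^{2\pi i/p}$, which is the root of unity of the Chen--Yang volume conjecture \cite{CY}. Put
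$$s=c-\tfrac12,\qquad \kappa=\lceil c/2\rceil .$$
We write $\sigma_1\geq\sigma_2$ for the two largest singular values of a matrix, and $|\gamma|$ for the word length of $\gamma\in\Delta_p$.

\begin{thm}\label{main}
For every $c\geq1$ there is a $p_0(c)$ such that $\bar\rho_p$ is faithful on $\Delta_p$ for all $p\geq p_0(c)$. Its image is a discrete subgroup of $PU(d-c-\kappa,\kappa)$. Moreover, there are constants $K,\alpha>0$, depending on $p$, such that
\begin{equation}\label{anosov}
\frac{\sigma_2}{\sigma_1}\big(\bar\rho_p(\gamma)\big)\le Ke^{-\alpha|\gamma|}\qquad\text{for all }\gamma\in\Delta_p .
\end{equation}
\end{thm}

Condition (\ref{anosov}) says that $\bar\rho_p$ is projective Anosov \cite{KLP,BPS}. Note that $p_0(c)$ does not depend on a mapping class.

\begin{cor}\label{cor}
Let $c\geq1$ and $p\geq\max\{p_0(c),13\}$.
\begin{itemize}
\item[(i)] The image of $\bar\rho_p$ is thin: it has infinite index in every arithmetic subgroup of its Zariski closure over $\BQ$ which contains it.
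\item[(ii)] The order of $\rho_{p,N}(\varphi)$ tends to infinity with $N$ if and only if $\varphi$ has infinite order in $\Delta_p$.
\end{itemize}
\end{cor}

We also find that each nonzero color, by itself, determines the stretch factor.

\begin{thm}\label{stretch}
Let $c\geq1$, and let $\varphi\in\Gamma_{1,1}$ be pseudo-Anosov with stretch factor $\lambda$. As $p\to\infty$, the spectral radius of $\rho_p(\varphi)$ tends to $\lambda^{c-1/2}$.
\end{thm}

The proofs go as follows. In Section~\ref{sec2} we construct vectors which are permuted, up to scalars, by $S$, and whose Hermitian products converge to a multiple of the kernel $(\tau-\bar\tau')^{s}$ on the upper half-plane $\BH$. This kernel has $\kappa$ negative squares, exactly as many as the TQFT form. For that reason the convergence of these products is enough to control operator norms, as we explain in Section~\ref{sec4}.

The limit gives no information about $T^m$ when $m$ is comparable to $p$. These powers are governed by a $c$-fold integral of a theta function, evaluated on the boundary of its domain. For $c=1$ it is a close relative of Riemann's non-differentiable function. We show in Section~\ref{sec3} that it has no unexpected zero. It follows that every large power of $T$, reduced modulo $p$, is close to a multiple of one fixed operator of rank one. Section~\ref{sec5} concludes with a ping-pong argument. This last step is in the spirit of hyperbolic Dehn filling (see \cite{We} for a version in Lie groups), but our dimensions are unbounded and we argue directly.

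\section{Gaussian vectors for a one-holed torus}\label{sec2}

From now on $c\geq1$ and $p$ is large. Put $\theta=\pi/p$ and $n=d-c-1$. Let $V_p$ be the complexified TQFT module of $\mathcal T_c$. Let $t,t^*$ be the operators of the twists about the meridian and the longitude, and let $Y,Z$ be the corresponding curve operators.

We recall the following facts; see \cite{BHMV}, \cite[\S2, \S4]{GM2}, \cite[\S2]{Sa} and \cite[\S2]{Ko}. The space $V_p$ has a non-degenerate Hermitian form $\la\ ,\ \ra$, which we take to be linear in the first variable. The operators $t,t^*$ preserve it, and $Y,Z$ are self-adjoint. The lollipop graphs $L_m$ with loop color $c+m$, for $0\le m\le n$, form an orthogonal basis. One has $\la L_m,L_m\ra=\beta_m\la L_{m-1},L_{m-1}\ra$ and
\begin{equation}\label{rec}
ZL_m=L_{m+1}+\beta_mL_{m-1}\quad(m<n),\qquad
\beta_m=\frac{\sin2m\theta\,\sin2(m+2c+1)\theta}{\sin2(m+c)\theta\,\sin2(m+c+1)\theta}.
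\end{equation}
On the lollipop with loop color $k$, the operators $Y$ and $t$ have eigenvalues $-\zeta_p^{k+1}-\zeta_p^{-k-1}$ and $\zeta_p^{(d+1)k(k+2)}$.

We number this basis from the other end. Let $X=\{\frac12,\frac32,\dots\}$. For $x\in X$ with $x\le n+\frac12$, put $e_x=L_m$, where $m=\frac p2-c-1-x$. Then, for a suitable unit multiple $T_p$ of $t$,
$$Ye_x=2\cos(2x\theta)\,e_x,\qquad T_pe_x=e^{\pi ix^2/p}e_x .$$
Conjugation by $S_p=tt^*t$ exchanges $Y$ and $Z$, and $S_p^2$ is a scalar. So $v=S_pe_{1/2}$ is an eigenvector of $Z$ with eigenvalue $2\cos\theta$. Write $v=\sum v^x$ with $v^x\in\BC e_x$, and define
$$w_c(x)=\prod_{l=1}^c\frac1{x^2-l^2},\qquad
r_p(x)=\cos^2x\theta\prod_{0<|l|\le c}\frac{(x+l)\theta}{\tan(x+l)\theta}.$$
Observe that $0<r_p(x)\le1$ for $0<x\le n+\frac12$.

\begin{lem}\label{weights}
After multiplying the Hermitian form by a nonzero real number, we have $\la v^x,v^x\ra=w_c(x)r_p(x)$. The form then has exactly $\kappa$ negative squares.
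\end{lem}

\begin{proof}
We use the following factorization, familiar from the Askey--Wilson polynomials \cite{AW}. Put
$$A_m=\frac{2\cos(m+1)\theta\,\sin(m+2c+2)\theta}{\sin2(m+c+1)\theta},\qquad
C_m=\frac{2\sin m\theta\,\cos(m+2c+1)\theta}{\sin2(m+c+1)\theta}.$$
Then $C_0=0$, $A_m+C_m=2\cos\theta$ and $A_{m-1}C_m=\beta_m$. Pairing (\ref{rec}) with $v$ gives, by induction, $\la L_{m+1},v\ra=A_m\la L_m,v\ra$. In particular no $v^x$ is zero. Since $\la v^x,v^x\ra=|\la L_m,v\ra|^2/\la L_m,L_m\ra$, we get
$$\frac{\la v^{x+1},v^{x+1}\ra}{\la v^x,v^x\ra}=\frac{C_m}{A_{m-1}}
=\frac{\sin2(x+1)\theta}{\sin2x\theta}\cdot\frac{\tan(x-c)\theta}{\tan(x+c+1)\theta}.$$
The function $w_cr_p$ satisfies the same recursion, being a constant multiple of $\sin2x\theta\prod_{|l|\le c}\cot(x+l)\theta$. Finally, $w_c(x)<0$ exactly for $x=c-\frac12,c-\frac52,\dots$.
\end{proof}

\begin{de}
For $0\le k\le n$, let
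$$v_k=\sum_xg_k(x)v^x,\qquad\text{where}\quad g_k(x)=\prod_{j=k+1}^{n}\Big(1-\frac{\sin^2x\theta}{\sin^2(j+\frac12)\theta}\Big).$$
\end{de}

Like the basis of \cite{GM2}, this is a split basis in the sense of Terwilliger \cite{Te}, but for a different ordering of the eigenvalues.

\begin{lem}\label{flip}
The vector $S_pv_k$ is a multiple of $v_{n-k}$.
\end{lem}

\begin{proof}
Let $W_k$ be the span of the $e_x$ with $x\le k+\frac12$. As $Z$ is tridiagonal with nonzero off-diagonal entries, $W_k=\{P(Z)e_{1/2}:\deg P\le k\}$. Hence $S_pW_{n-k}=\{P(Y)v:\deg P\le n-k\}$. The vector $P(Y)v$ lies in $W_k$ if and only if $P$ vanishes at the last $n-k$ eigenvalues of $Y$. Therefore $W_k\cap S_pW_{n-k}=\BC v_k$. Now apply $S_p$, and recall that $S_p^2$ is a scalar.
\end{proof}

Let $\CD\subset\BH$ be the set of points $m+i\eta$, where $m\in\BZ$ and $\eta\ne1$ is a positive rational number. For $\eta>1$ put $k_p(\eta)=\lfloor\theta^{-1}\arccot\eta\rfloor$ and $k_p(1/\eta)=n-k_p(\eta)$. Then $k_p(\eta)\theta\to\arccot\eta$ for every $\eta$. We define
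$$\psi_p(m+i\eta)=p^{s/2}\,T_p^m\,v_{k_p(\eta)} .$$
The purpose of this section is to prove the following. Complex powers always have their principal value.

\begin{thm}\label{gram}
For $\tau,\tau'\in\CD$ we have
$$\lim_{p\to\infty}\la\psi_p(\tau),\psi_p(\tau')\ra=\tfrac12\Gamma(-s)\big(-\pi i(\tau-\bar\tau')\big)^s .$$
\end{thm}

The sums involved have a large amount of cancellation, which comes from the identities
\begin{equation}\label{moments}
\sum_{x\in X}x^{2j}w_c(x)=0\qquad(0\le j<c).
\end{equation}
To see these, write $x^{2j}w_c(x)$ as a linear combination of the functions $\frac1{x-l}-\frac1{x+l}$. The sum of such a function over $X$ telescopes to the sum of $1/x$ over the half-integers with $|x|<l$, which is zero.

\begin{lem}\label{sum}
Let $\epsilon_\nu\to0^+$, and let $\Phi_\nu:X\to\BC$ satisfy $|\Phi_\nu|\le1$. Let $f_\nu$ be even holomorphic functions on discs exhausting $\BC$, such that $\Phi_\nu(x)=f_\nu(\epsilon_\nu x)$ whenever the right side is defined. Suppose $f_\nu(\xi)\to e^{-b\xi^2}$ locally uniformly, where $\re b\geq0$. Then
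$$\epsilon_\nu^{-2s}\sum_{x\in X}w_c(x)\Phi_\nu(x)\longrightarrow\tfrac12\Gamma(-s)\,b^s .$$
\end{lem}

\begin{proof}
Let $P_\nu$ and $P$ be the Taylor polynomials of order $2c-2$ of $f_\nu$ and $e^{-b\xi^2}$. By (\ref{moments}), the left side equals
$$\epsilon_\nu\sum_{\xi\in\epsilon_\nu X}\frac{\Phi_\nu(\xi/\epsilon_\nu)-P_\nu(\xi)}{\prod_{l=1}^c(\xi^2-l^2\epsilon_\nu^2)} .$$
The numerator is $O(\xi^{2c})$ for $\xi\le1$, by Cauchy's estimates, and $O(\xi^{2c-2})$ for $\xi\geq1$. Since $w_c(x)=O(x^{-2c})$ on $X$, the summand is $O(\min\{1,\xi^{-2}\})$, uniformly in $\nu$. By dominated convergence the limit is $\int_0^\infty\xi^{-2c}(e^{-b\xi^2}-P(\xi))\,d\xi$. Substituting $u=\xi^2$ gives the Cauchy--Saalsch\"utz integral for $\frac12\Gamma(-s)b^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gram}]
Let $\tau=m+i\eta$, $\tau'=m'+i\eta'$, $k=k_p(\eta)$ and $k'=k_p(\eta')$. By Lemma~\ref{weights},
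\begin{equation}\label{Phi}
\begin{gathered}
\la\psi_p(\tau),\psi_p(\tau')\ra=p^s\sum_{x\in X}w_c(x)\Phi_p(x),\\
\Phi_p(x)=r_p(x)g_k(x)g_{k'}(x)e^{\pi i(m-m')x^2/p},
\end{gathered}
\end{equation}
where we set $\Phi_p(x)=0$ for $x>n+\frac12$. We have $|\Phi_p|\le1$ on $X$. Locally uniformly in $\xi\in\BC$, we have $r_p(\xi\sqrt p)\to1$ and
$$\log g_k(\xi\sqrt p)=-\pi\xi^2\sum_{j=k+1}^n\frac\theta{\sin^2(j+\frac12)\theta}+O(1/p)\longrightarrow-\pi\xi^2\int_{\arccot\eta}^{\pi/2}\frac{du}{\sin^2u}=-\pi\eta\xi^2 .$$
Thus
\begin{equation}\label{gauss}
\Phi_p(\xi\sqrt p)\longrightarrow e^{\pi i(\tau-\bar\tau')\xi^2},
\end{equation}
and Lemma~\ref{sum} applies with $\epsilon=p^{-1/2}$.
\end{proof}

\section{A theta series and large powers of a Dehn twist}\label{sec3}

For $|u|\le1$, define
$$F_c(u)=\sum_{j\geq0}\frac{w_c(j+\frac12)}{w_c(\frac12)}\,u^{j(j+1)/2}.$$
By (\ref{moments}), $F_c(1)=0$. We will prove:

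\begin{thm}\label{zeros}
For every $c\geq1$, the only zero of $F_c$ in the closed unit disc is $u=1$.
\end{thm}

We first give the consequence that we need.

\begin{cor}\label{cusp}
Along a sequence of primes $p$, let $m_p$ be integers such that $|m_p|\le p/2$, $m_p\to\pm\infty$ and $m_p/p$ converges. Then there are $C_p\in\BC$ with $|C_p|\to\infty$ such that
$$C_p^{-1}\la T_p^{m_p}\psi_p(\tau),\psi_p(\tau')\ra\longrightarrow1\qquad\text{for all }\tau,\tau'\in\CD .$$
\end{cor}

\begin{proof}
By (\ref{Phi}), the Hermitian product is $p^s\sum w_c(x)\Phi_p(x)e^{\pi im_px^2/p}$. Let $z=\lim m_p/p$. If $z\ne0$, note that $\Phi_p\to1$ pointwise. So the sum tends to $w_c(\frac12)e^{\pi iz/4}F_c(e^{2\pi iz})$. This is nonzero by Theorem~\ref{zeros}, and we let $C_p$ be $p^s$ times this number. If $z=0$, then (\ref{gauss}) allows us to apply Lemma~\ref{sum} with $\epsilon=(|m_p|/p)^{1/2}$ and $b=\mp\pi i$. We take $C_p=\frac12\Gamma(-s)b^s|m_p|^s$.
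\end{proof}

The proof of Theorem~\ref{zeros} treats all colors at once. The case $c=1$ is immediate: the coefficients of $F_1$ with $j\geq1$ are negative, their sum is $-1$, and $u$ itself is one of the monomials. At the other extreme, the $j$-th coefficient of $F_c$ equals
$$(-1)^j(2j+1)\prod_{r=0}^{j-1}\frac{c-\frac12-r}{c+\frac32+r}.$$
So Jacobi's identity gives
\begin{equation}\label{jacobi}
\lim_{c\to\infty}F_c(u)=\prod_{m\geq1}(1-u^m)^3,\qquad\text{locally uniformly for }|u|<1 .
\end{equation}
Let $D=u\,d/du$ and $\omega_c=\frac12(c^2-\frac14)$. Comparing coefficients shows $(\omega_c-D)F_c=\omega_cF_{c-1}$. For $c\geq2$ put
$$a_c=\omega_c\frac{F_{c-1}}{F_c}=\omega_c-\frac{DF_c}{F_c}.$$
Taking the logarithmic derivative, we obtain for $c\geq3$
\begin{equation}\label{ladder}
a_{c-1}=a_c-\big(c-\tfrac12\big)-\frac{Da_c}{a_c}.
\end{equation}

\begin{lem}\label{base}
The only zero of $F_2$ in the closed disc is $u=1$, and $\re a_2\geq-\frac32$ in the open disc.
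\end{lem}

We postpone the proof of this lemma. The next argument uses the method of a first point of contact, as in the theory of differential subordinations \cite{MM}.

\begin{proof}[Proof of Theorem \ref{zeros}]
Let $R\le1$ be the largest radius such that, for all $c\geq3$, we have $F_c\ne0$ and $\re a_c>0$ on $|u|<R$. By (\ref{jacobi}), on any compact subset of the open disc both conditions hold for all but finitely many $c$. They hold at $u=0$, so $R>0$.

\smallskip
{\em Step 1. If $|u_0|=R$, $u_0\ne1$ and $c\geq3$, then $F_c(u_0)\ne0$.}

We first check that $F_c(u_0)\ne0$ for infinitely many $c$. If $R<1$, this follows from (\ref{jacobi}). If $R=1$, consider
$$Q(l^2)=\sum_{j\geq0}\frac{u_0^{j(j+1)/2}}{(j+\frac12)^2-l^2}\qquad(l=1,2,\dots).$$
Then $w_c(\frac12)F_c(u_0)$ is the divided difference of $Q$ at $1^2,\dots,c^2$. If it vanished for all large $c$, Newton's interpolation formula would make $Q$ a polynomial. But $Q(l^2)=O(l^{-1}\log l)$, so $Q$ would be zero. This contradicts $F_1(u_0)\ne0$.

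So if Step 1 fails, there is a $c\geq3$ with $F_c(u_0)=0$ and $F_{c+1}(u_0)\ne0$. Put $a(z)=a_{c+1}(u_0e^{-z})$ for small $z$ with $\re z\geq0$. This function is $C^2$ up to the boundary, since $w_c(x)=O(x^{-6})$. We have $a(0)=0$, and $\re a>0$ for $\re z>0$. Write $a(z)=\alpha z+\beta z^2+o(z^2)$. Hopf's lemma gives $\re\alpha>0$. Since $\re a\geq0$ on the imaginary axis, $\alpha$ is real and $\re\beta\le0$. Now (\ref{ladder}) gives
$$a_c(u_0e^{-z})=a(z)-\big(c+\tfrac12\big)+\frac{a'(z)}{a(z)}=\frac1z+\frac\beta\alpha-\big(c+\tfrac12\big)+o(1).$$
For small imaginary $z\neq0$, this has negative real part. That contradicts $\re a_c>0$ on $|u|<R$.

\smallskip
{\em Step 2. $R=1$.}

Suppose $R<1$. By Step 1 and Lemma~\ref{base}, no $F_c$ with $c\geq2$ vanishes on $|u|\le R$. By maximality of $R$, there are $c\geq3$ and $u_0$ with $|u_0|=R$ and $\re a_c(u_0)=0$. The number $a_c(u_0)$ is imaginary and nonzero. The number $Da_c(u_0)$ is real, because $u_0$ minimizes $\re a_c$ on its circle. By (\ref{ladder}),
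$$\re a_{c-1}(u_0)=-\big(c-\tfrac12\big)\le-\tfrac52 .$$
This contradicts the definition of $R$ if $c\geq4$, and Lemma~\ref{base} if $c=3$.

The two steps together prove the theorem for $c\geq3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{base}]
We have $F_2=\sum\phi_ku^k=1-\frac97u+\frac5{21}u^3+\cdots$, where $\phi_k\geq0$ for $k\geq2$. By (\ref{moments}), $\sum\phi_k=\sum k\phi_k=0$. Write $F_2=(1-u)^2\sum h_ku^k$. The sequence $(h_k)$ is convex, since $h_k-2h_{k-1}+h_{k-2}=\phi_k$. Moreover $h_0=1$ and $h_k=\sum_{j>k}(j-k-1)\phi_j\to0$. For a convex sequence tending to zero, $\re\sum h_ku^k\geq h_0/2$ in the open disc \cite[Ch.~V, (1.5)]{Zy}. Hence $|F_2|\geq\frac12|1-u|^2$ on the closed disc, which is the first assertion.

By the minimum principle, it remains to show that $\re a_2$ is bounded below near $u=1$, and that $\re a_2(e^{-iy})\geq-\frac32$ for $0<y\le\pi$.

Suppose first that $1\le y\le\pi$. Since $\sum_{k>3}\phi_k=\frac1{21}$, the function $F_2$ differs by at most $\frac2{21}$ from
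$$1-\tfrac97u+\tfrac27u^3=(1-u)\big(1-\tfrac27(u+u^2)\big).$$
Here $|1-u|\geq0.95$ and $\re(u+u^2)\le\frac18$. So $|F_2|\geq0.8$. As $|DF_2|\le\sum k|\phi_k|=\frac{18}7$, we get $\re a_2\geq\frac{15}8-\frac{18}{5.6}>-\frac32$.

Near $u=1$ we use Poisson summation. Put $u=e^{-z}$ and $G_c(z)=2\sum_{x\in X}w_c(x)e^{-zx^2/2}$, with $w_0=1$. Then $a_2=-G_1/2G_2$. For $c\geq1$ we have $G_c(0)=0$ and $2G_c'+c^2G_c=-G_{c-1}$. So for $\re z>0$, integrating along a segment,
$$G_c(z)=-\frac12\int_0^ze^{-c^2(z-\xi)/2}G_{c-1}(\xi)\,d\xi,\qquad
G_0(\xi)=\sqrt{\frac{2\pi}\xi}\sum_{k\in\BZ}(-1)^ke^{-2\pi^2k^2/\xi}.$$
Thus $G_1(z)=-\sqrt{2\pi z}\,e^{-z/2}B(z)$, where
$$B(z)=\int_0^1e^{zr^2/2}dr+z^{-1/2}\sum_{k\geq1}\frac{(-1)^k}{2\pi^2k^2}\int_0^z\xi^{3/2}e^{\xi/2}\,d\big(e^{-2\pi^2k^2/\xi}\big).$$
Let $|z|\le1$. Integration by parts bounds each of the last integrals by $\frac{11}5|z|^{3/2}|e^{z/2}|$. Hence
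$$|B(z)-1|\le\big(\tfrac16+\tfrac{11}{60}\big)|ze^{z/2}|=0.35\,|ze^{z/2}|,$$
and by continuity this also holds for $\re z=0$. The integral formula for $G_2$ now reads
$$a_2=\frac3{2z}\cdot\frac{B(z)}{J(z)},\qquad J(z)=\frac32\int_0^1\sqrt r\,e^{-3z(1-r)/2}B(zr)\,dr .$$
In particular $a_2=\frac3{2z}+O(1)$, so $\re a_2$ is bounded below near $u=1$.

Finally, let $z=iy$ with $0<y\le1$. Let $J_0$ be the integral $J$ with $B$ replaced by $1$, so that $|J-J_0|\le0.21y$. For the probability measure $\frac32\sqrt r\,dr$, the first three moments of $1-r$ are $\frac25$, $\frac8{35}$ and $\frac{16}{105}$. The Taylor bounds for cosine and sine give
$$\re J_0\geq1-\tfrac9{35}y^2,\qquad-\im J_0\geq\tfrac35y-\tfrac3{35}y^3 .$$
Therefore $\re J\geq\frac12$ and $\im J\le0$. It follows that
$$\re a_2=\frac3{2y}\im\frac BJ\geq\frac3{2y}\Big(\im\frac1J-\frac{|B-1|}{|J|}\Big)\geq-1.05 .\qedhere$$
\end{proof}

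\section{The limit representation}\label{sec4}

Let $\CP$ be the Hilbert space $\ell^2$ of sequences indexed by $k\geq0$, with its usual norm. Give it the Hermitian form
$$\la\xi,\xi'\ra=\sum_k\operatorname{sign}\big(\Gamma(k-s)\big)\,\xi_k\bar\xi'_k .$$
Exactly $\kappa$ of the signs are negative, so $\CP$ is a Pontryagin space. We use two standard facts \cite[Ch.~IX]{Bo}. Every dense subspace of $\CP$ contains a negative definite subspace of dimension $\kappa$. A form-preserving bijection between dense subspaces extends to a bounded invertible operator. We call such operators {\em isometries}.

For $|z|\le1$ let $E(z)\in\CP$ have coordinates $|\Gamma(k-s)/k!|^{1/2}z^k$. Since $\Gamma(k-s)/k!\sim k^{-s-1}$ and $s>0$, the map $E$ is continuous on the {\em closed} disc. The binomial series gives
\begin{equation}\label{kernel}
\la E(z),E(z')\ra=\Gamma(-s)(1-z\bar z')^s .
\end{equation}
Thus for $x,y$ on the circle, $\la E(x),E(y)\ra=0$ if and only if $x=y$. The vectors $E(z)$ are linearly independent. They span a dense subspace whenever $z$ ranges over a set with an accumulation point in the open disc.

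For a disc automorphism $g(z)=(az+b)/(\bar bz+\bar a)$ with $|a|^2-|b|^2=1$, the formula
\begin{equation}\label{pi}
\pi(g)E(z)=|a|^s(1+\bar bz/\bar a)^sE(gz)
\end{equation}
preserves (\ref{kernel}), and so defines an isometry. By (\ref{kernel}), an isometry which takes each line $\BC E(z)$ to $\BC E(gz)$ is unique up to a unit scalar. So $\pi$ is a projective representation. It is an analytic continuation of the holomorphic discrete series. For $c=1$ it is one of the actions on infinite-dimensional complex hyperbolic space studied by Monod \cite{Mo}.

Identify $\BH$ with the disc by $z=(\tau-i)/(\tau+i)$, and write $E(\tau)$ for $E(z)$. Put
$$\Psi(\tau)=2^{-1/2}(\pi/2)^{s/2}(1-i\tau)^sE(\tau).$$
Then $\la\Psi(\tau),\Psi(\tau')\ra$ is the limit in Theorem~\ref{gram}, and $\la\Psi(\tau),E(\infty)\ra$ is a nonzero constant.

\begin{lem}\label{embed}
For large $p$ there are form-preserving embeddings $V_p\subset\CP$ such that $\psi_p(\tau)\to\Psi(\tau)$ in norm for every $\tau\in\CD$.
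\end{lem}

\begin{proof}
Let $\CD'\subset\CD$ be a finite set, so large that the span $W$ of $\Psi(\CD')$ contains a negative definite subspace of dimension $\kappa$. Then $W$ is non-degenerate. By Theorem~\ref{gram}, there are $B_p\in GL(W)$ tending to $1$ such that $\psi_p(\tau)\mapsto B_p\Psi(\tau)$, for $\tau\in\CD'$, preserves the forms. By Lemma~\ref{weights}, the orthogonal complement of $\psi_p(\CD')$ in $V_p$ is positive definite. So it embeds in the infinite-dimensional positive definite space $W^\perp$. Now let $\CD'$ exhaust $\CD$ sufficiently slowly as $p\to\infty$.
\end{proof}

We fix these embeddings, and extend $S_p$ and $T_p$ by the identity on $V_p^\perp$. For a word $g$ in $S^{\pm1}$ and $T^{\pm1}$, we write $\rho_p(g)$ for the corresponding product of these isometries. The following criterion is standard.

\begin{lem}\label{criterion}
Suppose $\chi_\nu^j\to\chi^j$ in $\CP$ for each $j$, and the $\chi^j$ span a dense subspace. If $\la\xi_\nu,\chi_\nu^j\ra\to\la\xi,\chi^j\ra$ for all $j$, and $\la\xi_\nu,\xi_\nu\ra\to\la\xi,\xi\ra$, then $\xi_\nu\to\xi$ in norm.
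\end{lem}

\begin{proof}
The function $\|\xi\|^2-\la\xi,\xi\ra$ involves only finitely many coordinates, so it is weakly continuous. If $\|\xi_\nu\|\to\infty$ along a subsequence, then the unit vectors $\xi_\nu/\|\xi_\nu\|$ tend weakly to $0$, and their Hermitian squares tend to $0$. This is impossible. So $(\xi_\nu)$ is bounded. It then converges weakly to $\xi$, and $\|\xi_\nu\|\to\|\xi\|$.
\end{proof}

\begin{thm}\label{limit}
After multiplying $S_p$ and $T_p$ by unit scalars, $\rho_p(g)$ converges strongly to a unit multiple of $\pi(g)$, for every word $g$.
\end{thm}

\begin{proof}
Let $g$ be $S$ or $T$. By Lemma~\ref{flip} and the definitions,
$$\rho_p(g)\psi_p(i\eta)=\mu_p(\eta)\psi_p(g(i\eta)),\qquad\pi(g)\Psi(i\eta)=\mu(\eta)\Psi(g(i\eta))$$
for some scalars $\mu_p(\eta)$ and $\mu(\eta)$. Taking Hermitian products, we see from Theorem~\ref{gram} that $\mu_p(\eta)\overline{\mu_p(\eta')}\to\mu(\eta)\overline{\mu(\eta')}$. After rescaling by a unit scalar, we therefore have $\mu_p(\eta)\to\mu(\eta)$ for all $\eta$. So $\rho_p(g)\psi_p(i\eta)\to\pi(g)\Psi(i\eta)$. With these as test vectors, Lemma~\ref{criterion} gives $\rho_p(g)\xi\to\pi(g)\xi$ for all $\xi$. With the test vectors $\psi_p(i\eta)$, it gives the same for the inverses. By the Banach--Steinhaus theorem these operators are uniformly bounded, so strong convergence passes to products.
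\end{proof}

For $x,y\in\partial\BH$, let $R_{x,y}$ be the rank one operator $\xi\mapsto\la\xi,E(y)\ra E(x)$.

\begin{lem}\label{rankone}
Let $U_\nu$ be isometries, and let $p_\nu\to\infty$ and $|C_\nu|\to\infty$. Suppose that
$$C_\nu^{-1}\la U_\nu\psi_{p_\nu}(\tau),\psi_{p_\nu}(\tau')\ra\to\la R_{x,y}\Psi(\tau),\Psi(\tau')\ra\qquad\text{for all }\tau,\tau'\in\CD .$$
Then $C_\nu^{-1}U_\nu\to R_{x,y}$ in operator norm.
\end{lem}

\begin{proof}
The Hermitian square of $\bar C_\nu^{-1}U_\nu^{-1}\psi_{p_\nu}(\tau')$ tends to $0$, and $E(y)$ is isotropic. By Lemma~\ref{criterion}, this vector converges in norm to $\la\Psi(\tau'),E(x)\ra E(y)$. Now let $(\xi_\nu)$ be any bounded sequence, and pass to a subsequence along which $\la\xi_\nu,E(y)\ra$ has a limit $\alpha$. Then
$$\la C_\nu^{-1}U_\nu\xi_\nu,\psi_{p_\nu}(\tau')\ra=\la\xi_\nu,\bar C_\nu^{-1}U_\nu^{-1}\psi_{p_\nu}(\tau')\ra\to\la\alpha E(x),\Psi(\tau')\ra .$$
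A second application of Lemma~\ref{criterion} gives $C_\nu^{-1}U_\nu\xi_\nu\to\alpha E(x)$. Hence $(C_\nu^{-1}U_\nu-R_{x,y})\xi_\nu\to0$ for every bounded sequence.
\end{proof}

\begin{prop}\label{two}
\begin{itemize}
\item[(i)] If $m_p$ is as in Corollary~\ref{cusp}, then suitable scalar multiples of $T_p^{m_p}$ converge in norm to $R_{\infty,\infty}$.
\item[(ii)] Let $g_\nu$ be words such that $g_\nu(i)\to x$ and $g_\nu^{-1}(i)\to y$, where $x,y\in\partial\BH$. Let $a_\nu$ be the coefficient $a$ of $g_\nu$ in (\ref{pi}). Then there are integers $P_\nu$ and scalars $C_\nu$ with $|C_\nu|=|a_\nu|^s/|\Gamma(-s)|$ such that, for any choice of primes $p_\nu\geq P_\nu$, the operators $C_\nu^{-1}\rho_{p_\nu}(g_\nu)$ converge in norm to $R_{x,y}$.
\end{itemize}
\end{prop}

\begin{proof}
Part (i) is Corollary~\ref{cusp} combined with Lemma~\ref{rankone}. For (ii), work in the disc. We have $|a_\nu|\to\infty$, $\bar b_\nu/\bar a_\nu\to-\bar y$, and $g_\nu z\to x$ for $|z|<1$. By (\ref{kernel}) and (\ref{pi}),
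$$\Gamma(-s)|a_\nu|^{-s}\la\pi(g_\nu)E(z),E(z')\ra\longrightarrow\la R_{x,y}E(z),E(z')\ra .$$
Enumerate $\CD$. By Theorem~\ref{limit}, we can choose $P_\nu\geq\nu$ so that for $p\geq P_\nu$, and for $\tau,\tau'$ among the first $\nu$ points, $\la\rho_p(g_\nu)\psi_p(\tau),\psi_p(\tau')\ra$ is within $1$ of its limit as $p\to\infty$. Then Lemma~\ref{rankone} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stretch}]
Represent $\varphi$ by a word $g$, and let $r(p)$ be the spectral radius of $\rho_p(g)$. It is the same on $\CP$ as on $V_p$, since the determinant on $V_p$ has modulus one. Apply Proposition~\ref{two}(ii) to $g_\nu=g^\nu$. Here $x\ne y$ are the fixed points of $g$, so $R_{x,y}$ has a nonzero eigenvalue. The spectral radius is norm continuous at an operator of finite rank. Also $|a_\nu|/\lambda^\nu$ is bounded above and below. So for any choice of $p_\nu\geq P_\nu$, the numbers $(r(p_\nu)/\lambda^s)^\nu$ are bounded above and below, and $r(p_\nu)\to\lambda^s$. Every increasing sequence of primes has a subsequence with $p_\nu\geq P_\nu$, so $r(p)\to\lambda^s$.
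\end{proof}

\section{Faithfulness of the representation of $\Delta_p$}\label{sec5}

\begin{de}
A sequence of integers $(m_1,\dots,m_\ell)$ is {\em admissible} if $|m_j|\geq2$ for all $j$, and neither $(2,2)$ nor $(-2,-2)$ occurs as a pair of consecutive terms. In that case the word $T^{m_1}ST^{m_2}\cdots ST^{m_\ell}$ is called a {\em block} of length $\ell$.
\end{de}

In $PSL(2,\BZ)$, the inverse of a block is a block. The next lemma is an elementary part of the theory of geodesic continued fractions \cite{BHS}.

\begin{lem}\label{words}
\begin{itemize}
\item[(i)] Every $\gamma\in\Delta_p$ can be written as $T^{m_0}ST^{m_1}\cdots ST^{m_L}$, where $|m_j|\le p/2$ for all $j$ and $(m_1,\dots,m_{L-1})$ is admissible.
\item[(ii)] Let $g$ be a block of length $\ell$, and let $|\tau|\le\frac12$ and $\im\tau\geq0$. Then $\frac32\le|g\tau|<\infty$ and $\im g\tau\le(\frac49)^{\ell-1}\im\tau$.
\end{itemize}
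\end{lem}

\begin{proof}
For (i), take $L$ minimal and reduce the exponents modulo $p$. Any failure of admissibility would allow us to decrease $L$, by one of the relations
$$S^2=1,\qquad ST^{\pm1}S=T^{\mp1}ST^{\mp1},\qquad ST^{\pm2}ST^{\pm2}S=T^{\mp1}ST^{\mp3}ST^{\mp1}.$$

We prove (ii) by induction on $\ell$, together with the inequality $|g\tau-m_1|\le\frac23$. The case $\ell=1$ is clear. In general $g\tau=m_1-1/\tau'$, where $|\tau'|\geq\frac32$ and $|\tau'-m_2|\le\frac23$. Only the bound $|g\tau|\geq\frac32$ needs checking. It is clear if $|m_1|\geq3$. If $|m_2|\geq3$, it follows from $|1/\tau'|\le\frac37$. Otherwise $m_2=-m_1$, and the real part of $-1/\tau'$ has the sign of $m_1$.
\end{proof}

Let $I=\{x\in\BR:|x|\geq\frac32\}\cup\{\infty\}$. This is a closed arc of $\partial\BH$, disjoint from $SI$.

\begin{prop}\label{blocks}
For every $\epsilon>0$ there is an $\ell$ such that the following holds for all large $p$. If $g$ is a block of length $\ell$ with all $|m_j|\le p/2$, then some scalar multiple of $\rho_p(g)$ is within $\epsilon$, in operator norm, of an operator $R_{x,y}$ with $x,y\in I$.
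\end{prop}

\begin{proof}
Call $(g,p)$ bad if the conclusion fails. Suppose that for every $\ell$ there are bad pairs with $g$ of length $\ell$ and $p\to\infty$. Fix $\ell$. Pass to a subsequence along which each exponent is either constant or as in Corollary~\ref{cusp}.

Suppose that $r\geq1$ of the exponents are not constant. Then $g=h_0T^{n_1}h_1\cdots T^{n_r}h_r$, where the words $h_j$ are constant. Write $R=R_{\infty,\infty}$. Since $\rho_p(h_j)^{\pm1}$ converge strongly, the operators $\rho_p(h_j)R$ and $R\rho_p(h_j)$ converge in norm. By Proposition~\ref{two}(i), suitable multiples of $\rho_p(g)$ converge in norm to
$$\pi(h_0)R\,\pi(h_1)R\cdots R\,\pi(h_r).$$
For $0<j<r$, the word $h_j$ is $S$ or $Sg'S$, with $g'$ a block. By Lemma~\ref{words}(ii) with $\tau=0$, we have $h_j\infty\ne\infty$. So $\la\pi(h_j)E(\infty),E(\infty)\ra\ne0$. The limit is therefore a nonzero multiple of $R_{x,y}$, where $x=h_0\infty$ and $y=h_r^{-1}\infty$. Each of $h_0$ and $h_r^{-1}$ is trivial or of the form $g'S$, so $x,y\in I$ by the same lemma. This contradicts badness.

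Hence for each $\ell$ there is one block $g_\ell$ of length $\ell$ which is bad for arbitrarily large $p$. By Lemma~\ref{words}(ii) with $\tau=i/2$, along a subsequence $g_\ell(i/2)\to x$ and $g_\ell^{-1}(i/2)\to y$, with $x,y\in I$. The limits are the same for the base point $i$. Now Proposition~\ref{two}(ii) gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $x\in I$ put $\xi_x=S_pE(x)$. By Theorem~\ref{limit} and compactness, $\xi_x$ converges to a unit multiple of $\pi(S)E(x)$, uniformly in $x$. Since $SI\cap I=\emptyset$, there are constants $0<\delta\le1\le M$ such that, for all large $p$ and all $x,y\in I$,
$$|\la\xi_x,E(y)\ra|\geq\delta,\qquad M^{-1}\le\|\xi_x\|\le M,\qquad\|E(y)\|\le M,\qquad\|S_p\|\le M .$$
Apply Proposition~\ref{blocks} with $\epsilon=\delta^2/16M^3$, and fix a prime $p$ large enough for all of the above.

Let $g$ be a block as in that proposition. A scalar multiple $B$ of $\rho_p(Sg)$ differs by at most $M\epsilon$ from the rank one operator $\xi\mapsto\la\xi,E(y)\ra\xi_x$. Consequently
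$$\|\Lambda^2B\|\le\|B\|\cdot M\epsilon\le2M^3\epsilon=\tfrac12(\delta/2)^2 .$$
Let $\mathcal C$ be the set of vectors within $\delta/2M$ of some $\xi_{x'}$ with $x'\in I$. Their norms lie between $1/2M$ and $2M$. If $\xi\in\mathcal C$, then $\mu=\la\xi,E(y)\ra$ satisfies $|\mu|\geq\delta/2$, and
$$\|\mu^{-1}B\xi-\xi_x\|\le4M^2\epsilon/\delta\le\delta/2M .$$
Thus $B\xi\in\mu\,\mathcal C$. A product of $r$ such operators $B$ therefore has norm at least $(\delta/2)^r/4M^2$. So for $U=\rho_p(Sg_1\cdots Sg_r)$, with blocks $g_j$ as above,
$$\|\Lambda^2U\|\big/\|U\|^2\le16M^4\,2^{-r}.$$

Let $U'$ be the restriction of $U$ to $V_p$. We have $\|U'\|\geq1$, and $U$ is a unit scalar on $V_p^\perp$. Hence $\|U\|\le K_1\|U'\|$, where $K_1$ depends only on $p$. Also $\|\Lambda^2U'\|\le\|\Lambda^2U\|$. It follows that $(\sigma_2/\sigma_1)(U')\le16M^4K_1^2\,2^{-r}$.

Now write $\gamma\in\Delta_p$ as in Lemma~\ref{words}(i), so that $|\gamma|\le p(L+1)$. We may assume $L\geq1$. Cutting $(m_1,\dots,m_{L-1})$ into pieces of length $\ell$ gives
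$$\gamma=\gamma'\,Sg_1\cdots Sg_r\,\gamma'',\qquad r=\lfloor(L-1)/\ell\rfloor,$$
where $\gamma'$ and $\gamma''$ lie in a finite set depending only on $p$ and $\ell$. This proves (\ref{anosov}).

By (\ref{anosov}), only finitely many elements of $\Delta_p$ map into any compact subset of $PGL(V_p)$. So the image is discrete and the kernel is finite. The cocompact Fuchsian group $\Delta_p$ has no nontrivial finite normal subgroup, so the kernel is trivial. The signature was computed in Lemma~\ref{weights}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Let $G$ be the $\BQ$-group obtained by restriction of scalars from the projective unitary group of the TQFT form. The image of $\bar\rho_p$ lies in an arithmetic subgroup of $G$, by \cite{GM1}. Under the embedding $\zeta_p\mapsto-e^{\pi i/p}$ all the $\beta_m$ with $m\geq1$ become positive. So $G$ is anisotropic, and the Zariski closure $H$ of the image is reductive and anisotropic.

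If the image were arithmetic in $H$, it would be a cocompact lattice in $H(\BR)$. As it is isomorphic to $\Delta_p$, the symmetric space of $H(\BR)$ would have dimension two and would be the hyperbolic plane. Then $\Delta_p$ would be an arithmetic Fuchsian group. By Takeuchi's classification \cite{Ta}, the only primes for which this happens are $7$ and $11$.

(ii) The order of $\rho_{p,N}(\varphi)$ divides that of $\rho_{p,N+1}(\varphi)$, and $\bigcap_N(h^N)=0$. So these orders tend to infinity if and only if $\rho_p(\varphi)$ has infinite order. Its determinant is a root of unity, so this is equivalent to $\bar\rho_p(\varphi)$ having infinite order. Now apply Theorem~\ref{main}.
\end{proof}

\begin{rem}{\em
For $c=0$ we would have $s=-\frac12$. The form (\ref{kernel}) is then positive definite, and the vectors $E(x)$ do not exist on the boundary circle. This is where the proof distinguishes the closed torus from the one-holed torus.
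}\end{rem}

\begin{rem}{\em
We have used compactness arguments, so we obtain no explicit value of $p_0(c)$. We have not shown that $p_0$ can be chosen independently of $c$ for $1\le c\le d-2$. The method also leaves open the kernel problem in higher genus, because it relies on the number of negative squares being bounded as $p\to\infty$.
}\end{rem}

\end{document}
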